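\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,esint}
\theoremstyle{plain}
\newtheorem{thrm}{Theorem}[section]
\newtheorem{lem}[thrm]{Lemma}
\newtheorem{cor}[thrm]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Om}{\Omega}
\newcommand{\ep}{\epsilon}
\newcommand{\la}{\lambda}
\newcommand{\lan}{\langle}
\newcommand{\ran}{\rangle}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\vol}{\operatorname{vol}}

\begin{document}
\title[Riesz potential bounds in a convex domain]{Riesz potential bounds for the gradient of solutions to $p$-Laplace systems in a convex domain}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Om\subset\R^n$ be a convex domain, $n\ge2$, and let $1<p<\infty$. Suppose that $u=(u^1,\dots,u^N)$ solves $-\nabla\cdot(|\nabla u|^{p-2}\nabla u)=\mu$ in $\Om\cap B(x,r)$, where $\mu$ is a measure, with vanishing Neumann or Dirichlet data on $\partial\Om\cap B(x,r)$. We prove that
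\[
|\nabla u(x)|^{p-1}\le C\fint_{\Om\cap B(x,r)}|\nabla u|^{p-1}\,dy+C\int_0^r\frac{|\mu|(B(x,s))}{|\Om\cap B(x,s)|}\,ds ,
\]
where $C$ depends only on $n,p,N$, and not on $\Om$. The case $\mu=0$ contains the gradient bound of Banerjee and Lewis. The estimate extends the interior potential estimate of Kuusi and Mingione to the boundary of every convex domain and to all $p>1$. It also gives Lipschitz continuity for data in $L^{n,1}$, including $n=2$.
\end{abstract}
\maketitle

\section{Introduction}
We work in $\R^n$, $n\ge2$, and write $B(x,r)$ for an open ball, $|E|$ for Lebesgue measure, and $\fint_E$ for the mean over $E$. If $u=(u^1,\dots,u^N)$, then $\nabla u$ is the $N\times n$ matrix with rows $\nabla u^l$. The Euclidean inner product of vectors or matrices is $\lan\cdot,\cdot\ran$. Fix $1<p<\infty$ and a convex domain $\Om\subset\R^n$, possibly unbounded. For $x\in\overline\Om$ put
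\[ D(x,r)=\Om\cap B(x,r). \]
Let $\mu$ be a finite $\R^N$ valued Borel measure on $\overline\Om\cap B(x,r)$, with total variation $|\mu|$. We say that $u\in W^{1,p}(D(x,r),\R^N)$ solves the Neumann problem in $D(x,r)$ if
\begin{equation}\label{weak}
\int_{D(x,r)}|\nabla u|^{p-2}\lan\nabla u,\nabla\phi\ran\,dy=\int\lan\phi,d\mu\ran
\end{equation}
for all $\phi\in C_0^\infty(B(x,r),\R^N)$. The part of $\mu$ carried by $\partial\Om$ is the Neumann datum, which need not vanish.

\begin{thrm}\label{T1}
There is $C=C(n,p,N)$ such that, for every such $\Om,x,r,\mu,u$ and every $0<\rho<r$,
\begin{equation}\label{main}
\fint_{D(x,\rho)}|\nabla u|^{p-1}dy\le C\fint_{D(x,r)}|\nabla u|^{p-1}dy+C\int_\rho^r\frac{|\mu|(B(x,s))}{|D(x,s)|}\,ds .
\end{equation}
In particular, if $x\in\Om$ is a Lebesgue point of $|\nabla u|^{p-1}$, then
\begin{equation}\label{point}
|\nabla u(x)|^{p-1}\le C\fint_{D(x,r)}|\nabla u|^{p-1}dy+C\int_0^r\frac{|\mu|(B(x,s))}{|D(x,s)|}\,ds .
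\end{equation}
\end{thrm}

We say that $u\in W^{1,p}(D(x,r),\R^N)$ solves the Dirichlet problem if it has zero trace on $\partial\Om\cap B(x,r)$ and \eqref{weak} holds for $\phi\in C_0^\infty(D(x,r),\R^N)$.

\begin{thrm}\label{T2}
Estimates \eqref{main} and \eqref{point} also hold for solutions of the Dirichlet problem.
\end{thrm}

\begin{cor}\label{C1}
Let $\Om$ be a bounded convex domain of diameter $d$, and let $u\in W^{1,p}(\Om,\R^N)$ solve either problem in all of $\Om$. Then, with $C=C(n,p,N)$,
\[
|\nabla u(x)|^{p-1}\le C\,\frac{d^n}{|\Om|}\int\frac{d|\mu|(y)}{|x-y|^{n-1}}\qquad\mbox{for a.e. }x\in\Om .
\]
If $d\mu=f\,dy$, then for every $n\ge2$
\[
\|\nabla u\|_{L^\infty(\Om)}^{p-1}\le C\,d\,|\Om|^{-1/n}\,\|f\|_{L^{n,1}(\Om)} .
\]
\end{cor}
Here $\|f\|_{L^{n,1}(\Om)}=\int_0^{|\Om|}f^{**}(s)s^{1/n-1}ds$, where $f^{**}(s)$ is the mean over $(0,s)$ of the decreasing rearrangement of $|f|$. The assumption $u\in W^{1,p}$ is only qualitative. Indeed, \eqref{main} passes to any limit in which $|\nabla u_k|^{p-1}\to|\nabla u|^{p-1}$ in $L^1$ and $\limsup|\mu_k|(\overline B)\le|\mu|(\overline B)$ for all balls $B$. The fundamental solution shows that the order $n-1$ of the kernel is optimal.

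For $\mu=0$, Banerjee and Lewis \cite[Theorem 1.1]{BL} bounded $|\nabla u|^p$ in $D(x,r)$ by $Cr^{-n}\int_{D(x,4r)}|\nabla u|^p$, with $C$ depending on $n,p,N$ and $r^n/|D(x,r)|$. This follows from \eqref{point}, which also shows that the dependence on the last quantity is linear. Linear functions in thin cylinders show that this dependence cannot be improved. A parabolic Dirichlet version of their bound is in \cite{BDLS}.

For nonzero data in convex domains, Cianchi and Maz'ya \cite{CM,CM1} proved global Lipschitz bounds when $f\in L^{n,1}$ and $n\ge3$; see \cite{DP} for nonuniformly elliptic systems. In the plane \cite{CM1} requires $f\in L^q$, $q>2$. The scalar results of Antonini and Cianchi use a space which is still smaller than $L^{2,1}$, and they leave open whether that space is optimal \cite[Remark 1.3]{AC}. Corollary \ref{C1} reaches $L^{2,1}$ for the $p$-Laplacian in convex domains.

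Interior gradient bounds by the Riesz potential are due, for scalar equations, to Mingione \cite{Mi}, Duzaar and Mingione \cite{DM}, Kuusi and Mingione \cite{KM}, Dong and Zhu \cite{DZ}, and Nguyen and Phuc \cite{NP}. For systems they were proved by Kuusi and Mingione \cite{KM1} when $p\ge2$, and extended to superquadratic Orlicz growth in \cite{CKW}. To our knowledge, \eqref{point} is new in general convex domains for $p\ne2$ even if $N=1$, and it is new in the interior when $N>1$ and $p<2$.

The interior proofs rest on the decay of the oscillation of the gradient for solutions with $\mu=0$. In a convex domain there is no such decay, as the remark at the end of the paper shows. We use instead the subsolution inequality for $|\nabla u|^p$ of \cite{U,BL}, keeping its second order term. It makes certain weighted averages of $|\nabla u|^p$ almost monotone in the radius. The second order term gained at one scale pays for linearizing the system at the next, and this leaves an error linear in $\mu$. We borrow comparison on shrinking balls and an exit time from \cite{KM}, truncation in the target from \cite{DHM,KM1}, and Lipschitz truncation from \cite{AF}. Lemma \ref{Lmean} is a variant of Caffarelli's construction of mean values by an obstacle problem (see \cite{BH}).

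\section{Proof of Theorem \ref{T1}}
Unless otherwise indicated, $c$ and $C$ are positive constants depending only on $n,p,N$. For an $N\times n$ matrix $\xi$ let
\[
A(\xi)=|\xi|^{p-2}\xi,\qquad V(\xi)=|\xi|^{(p-2)/2}\xi,\qquad \ba(\xi)=I+(p-2)\frac{\xi^T\xi}{|\xi|^2},
\]
with $A(0)=V(0)=0$ and $\ba(0)=I$. Recall that
\begin{equation}\label{mono}
\lan A(\xi_1)-A(\xi_2),\xi_1-\xi_2\ran\approx|V(\xi_1)-V(\xi_2)|^2\approx(|\xi_1|+|\xi_2|)^{p-2}|\xi_1-\xi_2|^2 .
\end{equation}
A solution of \eqref{weak} with $\mu=0$ will be called \emph{$p$-harmonic}, so this term includes the boundary condition. By approximation, if $\phi\in W^{1,p}\cap L^\infty$ vanishes off a compact subset of a ball $B\subset B(x,r)$, then
\begin{equation}\label{test}
\Big|\int\lan A(\nabla u),\nabla\phi\ran\,dy\Big|\le\|\phi\|_\infty\,|\mu|(B).
\end{equation}

Convexity gives the doubling property $|D(y,s\rho)|\le s^n|D(y,\rho)|$ for $s\ge1$, $y\in\overline\Om$. Put $\kappa=n/(n-1)$. If $G$ is a bounded convex domain and $1\le q<\infty$, then
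\begin{equation}\label{sob}
\Big(\fint_G\Big|f-\fint_Gf\Big|^{q\kappa}\Big)^{1/q\kappa}\le C(n,q)\operatorname{diam}G\,\Big(\fint_G|\nabla f|^q\Big)^{1/q}.
\end{equation}
To see this, use John's theorem to write $G$ as the image of a convex set lying between $B(0,1)$ and $B(0,n)$, under an affine map whose linear part has norm at most $\operatorname{diam}G$. The mean of $f$ can be dropped from \eqref{sob} if $f$ vanishes on a fixed fraction of $G$. By doubling, this applies when $G=D(y,2\rho)$, $f=0$ off $B(y,\rho)$, and $\Om\not\subset B(y,2\rho)$.

Call a measurable symmetric matrix $\ba$ \emph{admissible} if its eigenvalues lie between $\min(1,p-1)$ and $\max(1,p-1)$. Each $\ba(\xi)$ is admissible. Moser's arguments use only doubling and \eqref{sob} (see \cite[Ch.\ 8]{GT}, \cite[Ch.\ 2, 5]{S}). They give the following facts for $\nabla\cdot(\ba\nabla f)$ with the natural boundary condition on $\partial\Om$, with constants independent of $\Om$.
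\begin{itemize}
\item[(M1)] A subsolution $f\ge0$ in $D(y,2\rho)$ satisfies $\sup_{D(y,\rho)}f\le C_q(\fint_{D(y,2\rho)}f^q)^{1/q}$ for every $q>0$.
\item[(M2)] For some $q_0>0$, a supersolution $f\ge0$ in $D(y,4\rho)$ satisfies $(\fint_{D(y,2\rho)}f^{q_0})^{1/q_0}\le C\inf_{D(y,\rho)}f$.
\item[(M3)] For some $\alpha_0>0$, if $\nabla\cdot(\ba\nabla f)=F$ in $D(y,2\rho)$, then $\rho^{\alpha_0}[f]_{C^{\alpha_0}(D(y,\rho))}\le C(\sup|f|+\rho^2\sup|F|)$.
\end{itemize}

Our first lemma is the argument of \cite{BL} in the form needed here. It and the next lemma are proved in the appendix.

\begin{lem}\label{Lhom}
Let $v$ be $p$-harmonic in $D(y,\rho')$ and let $\rho<\rho'$. Then $V(\nabla v)\in W^{1,2}(D(y,\rho))$, the traces of its rows on $\partial\Om$ are tangent to $\partial\Om$, and
\begin{equation}\label{lip}
\sup_{D(y,\rho)}|\nabla v|^p+\rho^2\fint_{D(y,\rho)}|\nabla V(\nabla v)|^2\le C(\rho'/\rho)\fint_{D(y,\rho')}|\nabla v|^p .
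\end{equation}
If $0\le\psi\in W^{1,2}(\Om)$ vanishes off $B(y,\rho)$, then
\begin{equation}\label{sub}
\int\lan\ba(\nabla v)\nabla|\nabla v|^p,\nabla\psi\ran\le-c\int\psi\,|\nabla V(\nabla v)|^2 .
\end{equation}
\end{lem}

The next four lemmas are stated at \emph{unit scale}. This means that $0\in\overline\Om$, that $B_\rho=B(0,\rho)$ and $D_\rho=D(0,\rho)$, and that $\Om\not\subset B_{128}$. Integrals and norms are then taken with respect to the measure $\vol(E)=|E\cap\Om|/|D_1|$.

\begin{lem}\label{Lmean}
There are $\alpha\in(0,1)$ and $\Lambda\ge1$ with the following property. Let $\mathcal P$ be the set of functions $\omega\ge0$ on $\Om$ which vanish off $B_1$ and satisfy $\int\omega=1$, $\|\omega\|_{C^\alpha(\Om)}\le\Lambda$. Let $\ba$ be admissible, and let $\eta\ge0$ be bounded and vanish off $B_{1/32}$, with $\int\eta=1$. Then there are $\omega\in\mathcal P$ and $0\le\psi\in W^{1,2}(\Om)$ such that $\psi=0$ off $B_1$, $\psi\ge c$ in $D_{1/16}$, and
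\begin{equation}\label{bal}
\int\lan\ba\nabla\psi,\nabla\varphi\ran=\int(\eta-\omega)\varphi\qquad\mbox{for all }\varphi\in W^{1,2}(D_4).
\end{equation}
\end{lem}
We increase $\Lambda$ so that $\mathcal P$ contains a multiple of $(1-|y|)_+$.

\begin{lem}\label{Llin}
Let $\ba_0$ be a constant admissible matrix and let $f\in W^{1,2}(D_4)$. Suppose that
\[ \Big|\int\lan\ba_0\nabla f,\nabla\varphi\ran\Big|\le M\rho^\alpha\int|\nabla\varphi| \]
whenever $y\in D_3$, $\rho\le1/2$, and $\varphi\in W^{1,2}(\Om)$ vanishes off $B(y,\rho)$. Then $|\nabla f|\le C(M+\|\nabla f\|_{L^2(D_4)})$ in $D_3$.
\end{lem}
\begin{proof}
Fix $y\in D_3$ and put $\rho_i=2^{-i-1}$. Let $f_i$ minimize $\int\lan\ba_0\nabla f_i,\nabla f_i\ran$ among functions equal to $f$ off $B(y,\rho_i)$. Taking $\varphi=f-f_i$ gives $\fint_{D(y,\rho_i)}|\nabla(f-f_i)|^2\le CM^2\rho_i^{2\alpha}$. After a linear change of variables, \eqref{lip} with $p=2$ applies to $f_0$ and to $f_{i+1}-f_i$. Thus $|\nabla f_0|\le C(M+\|\nabla f\|_2)$ in $D(y,\rho_1)$, and $|\nabla(f_{i+1}-f_i)|\le CM\rho_i^\alpha$ in $D(y,\rho_{i+2})$. Summing, we get $\fint_{D(y,\rho_{i+1})}|\nabla f|\le C(M+\|\nabla f\|_2)$ for every $i$.
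\end{proof}

We now compare $u$ with a $p$-harmonic map. Put $\gamma=(\kappa-1)/p$.

\begin{lem}\label{Lcomp}
Let $u$ solve the Neumann problem in $D_{64}$, let $H\ge1$ and $z\in\R^N$, and set
\[
m=\frac{|\mu|(B_{64})}{|D_1|},\qquad t=\int_{D_{64}\cap\{|u-z|>H\}}(1+|\nabla u|^{p-1}),\qquad Q=m+t^{1+\gamma}.
\]
Suppose that $m+t\le1/2$. Then there are a $p$-harmonic map $v$ in $D_{16}$, a Lipschitz map $\hat u$ on $D_4$, and a set $S\subset D_4$ such that $u=\hat u$ and $\nabla u=\nabla\hat u$ a.e.\ in $D_4\setminus S$, and
\begin{gather}
|\nabla v|,\,|\nabla\hat u|\le K\ \mbox{ in }D_4,\qquad\int_{D_4}|\nabla V(\nabla v)|^2\le C,\label{c1}\\
\int_S(1+|\nabla u|^{p-1})+\int_{D_4}|V(\nabla\hat u)-V(\nabla v)|^2\le CQ.\label{c2}
\end{gather}
Here $K$ and $C$ depend only on $n,p,N,H$.
\end{lem}
\begin{proof}
Take $z=0$ and write $U=|u|$, $h=|\nabla u|$. Let $\beta:[0,\infty)\to[0,1]$ be piecewise linear and nondecreasing, with $\beta(0)=0$. Then
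\[
\Big\lan A(\nabla u),\nabla\Big(\beta(U)\frac uU\Big)\Big\ran=h^{p-2}\Big[\beta'(U)|\nabla U|^2+\frac{\beta(U)}U(h^2-|\nabla U|^2)\Big].
\]
So for a cutoff $0\le\chi\le1$ supported in $B_{64}$, \eqref{test} gives
\begin{equation}\label{cacc}
\int\chi\min\{\beta'(U),\beta(U)/U\}\,h^p\le m+\int|\nabla\chi|\,\beta(U)\,h^{p-1}.
\end{equation}
Put $t(\rho,\la)=\int_{D_\rho\cap\{U>\la\}}(1+h^{p-1})$. For $\la\ge2\la_0>0$ and $\rho=32$ or $64$, the choice $\beta(s)=\min\{(s-\la_0)_+/(2\la),1\}$ yields
\begin{equation}\label{band}
\int_{D_{\rho/2}\cap\{\la<U\le2\la\}}h^p\le C\la\,(m+t(\rho,\la_0)).
\end{equation}

Let $\sigma=m+t$ and $\la\ge2H$. The function $\min\{(U-\la)_+/\la,1\}$ vanishes on at least half of $D_{32}$. Hence \eqref{sob} and \eqref{band} give $\vol(D_{32}\cap\{U>2\la\})\le C(\la^{1-p}\sigma)^\kappa$. By H\"older's inequality and \eqref{band} again,
\begin{equation}\label{tail}
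\int_{D_{32}\cap\{2\la<U\le4\la\}}h^{p-1}\le C(\la\sigma)^{(p-1)/p}(\la^{1-p}\sigma)^{\kappa/p}=C\sigma^{1+\gamma}\la^{-(p-1)\gamma}.
\end{equation}
Summing over $\la=2^iH$, $i\ge1$, we obtain $t(32,4H)\le C\sigma^{1+\gamma}\le CQ$.

Let $L=16H$ and $\tilde u=u\min\{1,L/U\}$, so that $|\nabla\tilde u|\le h\min\{1,L/U\}$. Apply \eqref{band} with $\rho=32$, $\la_0=4H$, $\la=2^{i-1}L$, $i\ge0$. Since $\sum2^{i(1-p)}<\infty$, we get
\begin{equation}\label{out}
\int_{D_{16}\cap\{U>L/2\}}|\nabla\tilde u|^p\le CQ .
\end{equation}
Next use \eqref{cacc} with $\beta(s)=\min\{s/L,1\}$ and with $\chi^p$ in place of $\chi$. On $\{U<L\}$ we absorb the last term by Young's inequality, and on $\{U\ge L\}$ we bound it by $Ct$. Together with \eqref{out} this gives $\int_{D_{16}}|\nabla\tilde u|^p\le C$.

Let $v$ minimize $\int_{D_{16}}|\nabla v|^p$ among maps equal to $\tilde u$ off $B_{16}$. Projection onto the ball of radius $L$ does not increase the energy, so $|v|\le L$ by uniqueness. By \eqref{lip}, $|\nabla v|\le K_1$ in $D_{12}$ for some $K_1=K_1(H)\ge1$, and the last inequality in \eqref{c1} holds.

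Put $w=\tilde u-v$ and $\vartheta=\min\{1,(2-2U/L)_+\}$. Then $|w|\le2L$, and $\nabla u=\nabla\tilde u$ where $\vartheta>0$. Using $\vartheta w$ in \eqref{test}, and then \eqref{out}, we find $|\int\vartheta\lan A(\nabla\tilde u),\nabla w\ran|\le CQ$. Since $\int\lan A(\nabla v),\nabla w\ran=0$, \eqref{mono} gives
\[
c\int_{D_{16}}|V(\nabla\tilde u)-V(\nabla v)|^2\le CQ+\int_{D_{16}\cap\{U>L/2\}}|\nabla\tilde u|^{p-1}|\nabla w| .
\]
Now $|\nabla w|^p\le C|\nabla\tilde u|^p+C|V(\nabla\tilde u)-V(\nabla v)|^2$. So Young's inequality and \eqref{out} imply
\begin{equation}\label{en}
\int_{D_{16}}|V(\nabla\tilde u)-V(\nabla v)|^2\le CQ .
\end{equation}
In particular, the integral of $|\nabla\tilde u|^p$ over $D_{12}\cap\{|\nabla\tilde u|>2K_1\}$ is at most $CQ$.

Finally let $\mathcal M(y)=\sup_{s>0}\fint_{D(y,s)}\mathbf 1_{D_{12}}|\nabla\tilde u|$, and let $S$ be the part of $D_4$ where $\mathcal M>4K_1$ or $U>L$. The weak type inequality and the bound for $t(32,4H)$ give $\vol(S)\le CQ$. Also
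\[
\int_Sh^{p-1}\le t(32,L)+\int_S|\nabla\tilde u|^{p-1}\le CQ .
\]
Telescoping \eqref{sob} gives $|\tilde u(y)-\tilde u(y')|\le C|y-y'|(\mathcal M(y)+\mathcal M(y'))$ at Lebesgue points $y,y'\in D_4$. Thus $u$ is $CK_1$-Lipschitz on $D_4\setminus S$, after removing a null set. Let $\hat u$ be a Lipschitz extension with constant $K=CK_1\ge K_1$. Then \eqref{c2} follows from \eqref{en} and the bounds on $S$.
\end{proof}

By itself \eqref{c2} shows only that $|\nabla\hat u|^p$ and $|\nabla v|^p$ differ by $O(Q^{1/2})$ in $L^1$. The next lemma is the main step. It shows that the first order part of this difference cancels against $\omega-\eta$.

\begin{lem}\label{Lkey}
Let $v,\hat u,Q,K$ be as in Lemma \ref{Lcomp}, and suppose that $\int_{D_4}|\nabla v|^p\ge\theta>0$. Let $v'$ be $p$-harmonic in $D_{16}$, with $|\nabla v'|\le K$ in $D_4$, and put
\[
E^2=\int_{D_4}|\nabla V(\nabla v')|^2+\int_{D_4}|V(\nabla v')-V(\nabla v)|^2 .
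\]
Let $\psi,\eta,\omega$ be as in Lemma \ref{Lmean} with $\ba=\ba(\nabla v)$, and suppose that $\zeta=\omega-\eta$ satisfies $\|\zeta\|_{C^\alpha}\le M$. Then for every $\ep>0$,
\begin{equation}\label{key}
\Big|\int(|\nabla\hat u|^p-|\nabla v|^p)\,\zeta\Big|\le\ep E^2+C_\ep Q,
\end{equation}
where $C_\ep$ depends only on $n,p,N,H,\theta,M,\ep$.
\end{lem}
\begin{proof}
In this proof constants may depend on $H,\theta,M$, and norms are taken over $D_4$. The left side of \eqref{key} is at most $CQ^{1/2}$. This proves the lemma if $E$ exceeds a fixed positive number, so we assume that $E$ is small. Define $\xi$ by $V(\xi)=\fint_{D_4}V(\nabla v')$. By \eqref{sob},
\begin{equation}\label{xi}
\|V(\nabla v')-V(\xi)\|_2+\|V(\nabla v)-V(\xi)\|_2\le CE,\qquad c\le|\xi|\le K .
\end{equation}
Write $O(E)$ for any function with $L^2$ norm at most $CE$. Put
\[
e=\frac\xi{|\xi|},\qquad\ba_0=\ba(\xi),\qquad X=\frac{V(\nabla v')}{|V(\xi)|},\qquad Y=\frac{A(\nabla v)}{|A(\xi)|}.
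\]
Then $X,Y$ are bounded, and $X-e$, $Y-e$, $\nabla X$ and $\ba(\nabla v)-\ba_0$ are all $O(E)$. The rows $X^l$ are tangent to $\partial\Om$. The rows $Y^l$ satisfy $\int\lan Y^l,\nabla\varphi\ran=0$ when $\varphi$ is supported in $B_4$.

Call $Z\in L^2(D_4,\R^n)$ \emph{null} if $\int\lan Z,\nabla\varphi\ran=0$ for all $\varphi\in W^{1,2}(D_4)$. Write $Z\simeq Z'$ if $Z-Z'$ is a null field plus $O(E)$. For matrices this is meant row by row. We claim that there is a Lipschitz map $\Phi$, supported in $B_3$, with
\begin{equation}\label{adj}
\|\Phi\|_{W^{1,\infty}}\le C,\qquad A'(\xi)\nabla\Phi\simeq\zeta A(\xi).
\end{equation}

To prove the claim, let $\psi_0$ solve $\nabla\cdot(\ba_0\nabla\psi_0)=\zeta$ in the convex domain $D_4$, with zero conormal derivative on $\partial D_4$. This is possible because $\int\zeta=0$. Neumann solutions with $L^2$ data in bounded convex domains belong to $W^{2,2}$ \cite[Theorem 3.2.1.3]{G}. So $\ba_0\nabla\psi_0\in W^{1,2}(D_4)$, and its trace is tangent to the boundary. By \eqref{sob} and Lemma \ref{Llin}, $|\nabla\psi_0|\le C$ in $D_3$. Let $\ba_1$ equal $\ba(\nabla v)$ in $D_1$ and $\ba_0$ elsewhere. By \eqref{bal},
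\[
\int\lan\ba_1\nabla(\psi_0-\psi),\nabla\varphi\ran=\int_{D_1}\lan(\ba(\nabla v)-\ba_0)\nabla\psi_0,\nabla\varphi\ran
\]
for all $\varphi\in W^{1,2}(D_4)$. Hence $\nabla(\psi_0-\psi)=O(E)$, and in particular $\nabla\psi_0=O(E)$ off $B_1$. Choose $\chi\in C_0^\infty(B_2)$ equal to $1$ on $B_1$, and define the bounded functions
\[ \phi^l=\chi\lan X^l,\nabla\psi_0\ran,\qquad1\le l\le N . \]
Since $|\nabla(\chi X)||\nabla\psi_0|=O(E)$, we have
\begin{equation}\label{dphi}
\nabla\phi^l=\chi\,(\nabla^2\psi_0)X^l+O(E).
\end{equation}

Suppose that $P,W$ are $W^{1,2}$ vector fields, bounded in $D_3$ and tangent to $\partial\Om$, and that $P$ is supported in $B_2$. Then
\begin{equation}\label{br}
\lan W,\nabla\ran P+(\nabla\cdot W)P-\lan P,\nabla\ran W-(\nabla\cdot P)W\quad\mbox{is null.}
\end{equation}
Indeed, this field is the divergence of the antisymmetric matrix $P\otimes W-W\otimes P$, which annihilates the normal on $\partial D_4$. One integration by parts against the gradient of a smooth function proves \eqref{br}. Taking $P=\chi X^l$ and $W=\ba_0\nabla\psi_0$, and using \eqref{dphi}, we get
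\begin{equation}\label{first}
\ba_0\nabla\phi^l\simeq\zeta X^l\simeq\zeta Y^l\simeq\zeta e^l .
\end{equation}

Let $f^l\in W^{1,2}(D_4)$ be the function, with the same mean as $\phi^l$, for which $\ba_0\nabla f^l-\zeta Y^l$ is null. Then $\|f\|_{W^{1,2}}\le C$, and \eqref{first} gives $\|f-\phi\|_{W^{1,2}}\le CE$. If $\varphi$ is as in Lemma \ref{Llin}, then
\[
\Big|\int\lan\ba_0\nabla f^l,\nabla\varphi\ran\Big|=\Big|\int(\zeta-\zeta(y))\lan Y^l,\nabla\varphi\ran\Big|\le C\rho^\alpha\int|\nabla\varphi| .
\]
Thus $\|f\|_{W^{1,\infty}(D_3)}\le C$. Choose $\chi_1\in C_0^\infty(B_3)$ equal to $1$ on $B_2$, and put $\Phi=|\xi|\chi_1f$. Then $\|\Phi\|_{W^{1,\infty}}\le C$ and $\nabla\Phi=|\xi|\nabla\phi+O(E)$. So $\nabla\phi$ is a bounded function plus $O(E)$, and consequently
\begin{equation}\label{prod}
|X-e|\,|\nabla\phi|=O(E).
\end{equation}

Now take $P=\phi^iX^i$ and $W=X^l$ in \eqref{br}, and sum over $i$. This gives
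\[
\sum_i\lan X^l,\nabla\phi^i\ran X^i\simeq\lan X,\nabla\phi\ran X^l .
\]
By \eqref{dphi} and the symmetry of $\nabla^2\psi_0$, we have $\lan X^l,\nabla\phi^i\ran=\lan X^i,\nabla\phi^l\ran+O(E)$. By \eqref{prod} we may then replace $X$ by $e$, and we obtain $e^Te\,\nabla\phi^l\simeq\lan e,\nabla\phi\ran e^l$. Since $\ba_0=I+(p-2)e^Te$, \eqref{first} becomes
\[ \nabla\phi+(p-2)\lan e,\nabla\phi\ran e\simeq\zeta e . \]
The left side is $|\xi|^{2-p}A'(\xi)\nabla\phi$, so \eqref{adj} is proved.

We also need an elementary inequality. For $|\xi_1|,|\xi_2|\le K$ put
\begin{multline*}
R(\xi_1,\xi_2)=|\xi_2-\xi_1|^2+|A(\xi_2)-A(\xi_1)-A'(\xi)(\xi_2-\xi_1)|\\
+\big||\xi_2|^p-|\xi_1|^p-p\lan A(\xi),\xi_2-\xi_1\ran\big| .
\end{multline*}
Then for every $\ep>0$,
\begin{equation}\label{R}
R(\xi_1,\xi_2)\le\ep|V(\xi_1)-V(\xi)|^2+C_\ep|V(\xi_2)-V(\xi_1)|^2 .
\end{equation}
If $\xi_1$ and $\xi_2$ both lie within $|\xi|/2$ of $\xi$, Taylor's formula gives $R\le C(|\xi_1-\xi|+|\xi_2-\xi_1|)|\xi_2-\xi_1|$, and \eqref{R} follows from \eqref{mono}. Otherwise $|V(\xi_1)-V(\xi)|+|V(\xi_2)-V(\xi_1)|\ge c$. In that case \eqref{R} holds because $R$ is bounded and tends to zero uniformly as $|V(\xi_2)-V(\xi_1)|\to0$.

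Let $w=\hat u-v$ and $I=\int_{D_4}R(\nabla v,\nabla\hat u)$. By \eqref{c2}, \eqref{xi} and \eqref{R}, $I\le C\ep E^2+C_\ep Q$. By \eqref{test} and \eqref{c2}, $|\int\lan A(\nabla\hat u)-A(\nabla v),\nabla\Phi\ran|\le CQ$. Pairing \eqref{adj} with $\nabla w$, and using the symmetry of $A'(\xi)$, we conclude that
\begin{align*}
\Big|\int(|\nabla\hat u|^p-|\nabla v|^p)\zeta\Big|&\le p\Big|\int\zeta\lan A(\xi),\nabla w\ran\Big|+CI\\
&\le p\Big|\int\lan A'(\xi)\nabla w,\nabla\Phi\ran\Big|+CEI^{1/2}+CI\\
&\le C(Q+EI^{1/2}+I).
\end{align*}
This gives \eqref{key} after renaming $\ep$.
\end{proof}

We can now prove \eqref{main}. We may assume that $\sup_{y\in\Om}|y-x|\ge r$, since otherwise $r$ can be decreased without changing $D(x,r)$. Put $\tau=1/256$ and $r_j=\tau^{j+1}r$. By doubling we may assume that $\rho\le4r_0$. Let $J$ be the largest integer with $4r_J\ge\rho$. After multiplying $u$ by a constant, we may also assume that the right side of \eqref{main}, taken with $C=1$, equals a small number $\delta=\delta(n,p,N)$ to be chosen. It suffices to prove that
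\begin{equation}\label{goal}
\fint_{D(x,4r_J)}|\nabla u|^{p-1}\le C .
\end{equation}

By \emph{scale $j$} we mean the unit scale for the map $y\mapsto u(x+r_jy)/r_j$. This rescaling preserves the size of gradients. Let $H$ be a constant to be fixed below, let $K=K(H)$ be as in Lemma \ref{Lcomp}, and put
\[
g=\min\{|\nabla u|,K\}^p,\qquad k_j=\sup_{\omega\in\mathcal P}\int g\,\omega\quad\mbox{(computed at scale $j$)}.
\]
At scale $j$ we have $c\int_{D_{1/2}}g\le k_j\le\Lambda\int_{D_1}g$. Hence $k_{j+1}\le C_0k_j$, where $C_0\ge1$ does not depend on $H$. Put $\theta=1/(2C_0)$.

We shall choose points $z_j\in\R^N$ inductively. Let $m_j,t_j,Q_j,v_j,\hat u_j,S_j$ be the objects of Lemma \ref{Lcomp} at scale $j$, with $z=z_j$. By doubling,
\[
m_j=\frac{r_j|\mu|(B(x,64r_j))}{|D(x,r_j)|}\le C\int_{64r_j}^{128r_j}\frac{|\mu|(B(x,s))}{|D(x,s)|}\,ds,\qquad\mbox{so}\quad\sum_{j\le J}m_j\le C\delta .
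\]

First we choose $z_0$. At scale $0$, use \eqref{cacc} in $B_{128}$ with $\beta(s)=\min\{s/\la,1\}$. This gives
\begin{equation}\label{start}
\int_{D_{64}\cap\{|u-z|<\la\}}|\nabla u|^p\le C\delta\la\qquad\mbox{for all }z\in\R^N,\ \la>0 .
\end{equation}
Let $\la_0$ be the infimum of the radii of balls in $\R^N$ whose preimage under $u$ fills at least half of $D_{64}$. Suppose that $\la_0>0$. Covering such a ball of radius $2\la_0$ by balls of radius $\la_0/4$, we find $z$ with $|u-z|\le\la_0/4$ on a fraction $c(N)$ of $D_{64}$. On the other hand, $|u-z|\ge\la_0/2$ on at least half of $D_{64}$. Applying \eqref{sob} and \eqref{start} to $\min\{|u-z|,\la_0/2\}$ gives $\la_0^p\le C\delta\la_0$. Thus for small $\delta$ there is $z_0$ with $|u-z_0|\le1/2$ on half of $D_{64}$. The same two inequalities, applied to $(\min\{|u-z_0|,1\}-1/2)_+$, give $\vol(D_{64}\cap\{|u-z_0|>1\})\le C\delta$. Since also $g\le K|\nabla u|^{p-1}$, we have
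\begin{equation}\label{init}
t_0\le C\delta,\qquad k_0\le CK\delta .
\end{equation}

Next suppose that
\begin{equation}\label{ind}
k_j\le1\quad\mbox{and}\quad m_j+t_j\le\delta_0,
\end{equation}
where $\delta_0=\delta_0(n,p,N,H)$ is small, and work at scale $j$. By \eqref{c1} and \eqref{c2},
\begin{equation}\label{close}
\int_{D_4}\big|g-|\nabla v_j|^p\big|\le C(H)Q_j^{1/2}\le\frac\theta{2\Lambda}.
\end{equation}
So $\int_{D_{1/2}}|\nabla v_j|^p\le C$, and \eqref{lip} gives $|\nabla v_j|\le C_1$ in $D_{1/4}$, with $C_1$ \emph{independent of $H$}. We now fix $H=64C_1+1$. From here on all constants depend only on $n,p,N$.

Let $w=\hat u_j-v_j$, let $\bar w$ be its mean over $D_{1/4}=D_{64\tau}$, and put $z_{j+1}=(v_j(0)+\bar w)/\tau$. In $D_{1/4}\setminus S_j$ we have $|\nabla u|\le K$, and $|u-\tau z_{j+1}|>H\tau$ implies $|w-\bar w|>\tau$. By \eqref{mono} and \eqref{c2}, $\int_{D_4}|\nabla w|^{\max(p,2)}\le CQ_j$. Therefore \eqref{sob}, Chebyshev's inequality and \eqref{c2} give, for small $\delta_0$,
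\begin{equation}\label{trec}
t_{j+1}\le CQ_j\le Cm_j+t_j/2 .
\end{equation}

Put $d_j=\int_{D_{1/16}}|\nabla V(\nabla v_j)|^2$, computed at scale $j$. By \eqref{c1}, $d_j\le C$. Suppose that $j\ge1$, that \eqref{ind} holds for $j-1$ and $j$, and that $k_j>\theta$. We claim that for every $\ep>0$,
\begin{equation}\label{krec}
k_{j+1}\le k_j-c_1d_j+\ep\,d_{j-1}+C_\ep(Q_j+Q_{j-1}),
\end{equation}
with $c_1>0$ independent of $\ep$. Indeed, a member of $\mathcal P$ at scale $j+1$ becomes, at scale $j$, a density $\eta$ vanishing off $B_\tau$, with $\int\eta=1$ and $\|\eta\|_{C^\alpha}\le C$. Take $\psi$ and $\omega$ from Lemma \ref{Lmean} with $\ba=\ba(\nabla v_j)$. By \eqref{bal} and \eqref{sub},
\[ \int|\nabla v_j|^p(\eta-\omega)\le-c_1d_j . \]
By \eqref{close}, $\int_{D_4}|\nabla v_j|^p\ge\theta/(2\Lambda)$. So Lemma \ref{Lkey} applies, with $v'$ the rescaling of $v_{j-1}$. Since $4\tau<1/16$, and since the gradients of $\hat u_j$ and $\hat u_{j-1}$ agree off the two exceptional sets, \eqref{c2} gives $E^2\le C(d_{j-1}+Q_j+Q_{j-1})$. Finally, $g=|\nabla\hat u_j|^p$ off $S_j$. Hence
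\[
\int g\,\eta\le\int g\,\omega-c_1d_j+C\ep\,d_{j-1}+C_\ep(Q_j+Q_{j-1}).
\]
Taking the supremum over $\eta$ and renaming $\ep$ proves \eqref{krec}. Fix $\ep\le c_1$ so small that $\ep d_j\le1/4$ whenever $d_j$ is defined.

We show by induction that \eqref{ind} holds for all $j\le J$ if $\delta$ is small. By \eqref{init} it holds for $j=0$, and $k_0\le\theta$. Suppose that it holds for $j\le i$, where $i<J$. Summing \eqref{trec} gives
\[ \sum_{j\le i+1}t_j+\sum_{j\le i}Q_j\le C\delta, \]
so $m_{i+1}+t_{i+1}\le\delta_0$. Let $i_0\le i$ be the last index with $k_{i_0}\le\theta$. Then $k_{i_0+1}\le1/2$. Summing \eqref{krec} over $i_0<j\le i$, we get
\[ k_{i+1}\le\tfrac12+\ep\,d_{i_0}+C\delta\le1 . \]
This completes the induction. Now \eqref{c1} and \eqref{c2} at scale $J$ give \eqref{goal}, and \eqref{main} is proved. Letting $\rho\to0$ gives \eqref{point}. \hfill$\Box$

\section{Proof of Theorem \ref{T2} and Corollary \ref{C1}}
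Theorem \ref{T1} covers radii below $d_0=\operatorname{dist}(x,\partial\Om)$. If $x'$ is a nearest boundary point and $s\ge d_0$, then $B(x,s)\subset B(x',2s)\subset B(x,3s)$. By doubling it is therefore enough to prove Theorem \ref{T2} for $x\in\partial\Om$. At every scale, at least half of $B_\rho$ then lies outside $\Om$. Extension by zero gives
\begin{equation}\label{P0}
\int_{D_\rho}|f|^q\le C\rho^q\int_{D_\rho}|\nabla f|^q\qquad\mbox{if $f$ has zero trace on }\partial\Om\cap B_\rho .
\end{equation}

We repeat Section 2. Now $p$-harmonic maps, and test functions for the system, have zero trace on $\partial\Om$. No boundary condition is imposed on the scalar function $\psi$, and Lemma \ref{Lmean} is unchanged. Lemma \ref{Lhom} holds with ``normal'' in place of ``tangent'', as shown in the appendix. Hence Lemma \ref{Llin} also holds, with the same proof, when $f$ and $\varphi$ have zero trace on $\partial\Om$.

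In Lemma \ref{Lcomp} take $z=0$. All the test functions in its proof then have zero trace. We also need $\hat u=0$ on $\partial\Om$. Let $y\in D_4$ be a Lebesgue point, and let $s=\operatorname{dist}(y,\partial\Om)<4$. The zero extension of $\tilde u$ vanishes on a fixed fraction of $B(y,2s)\subset B_{12}$. Poincar\'e's inequality and telescoping give $|\tilde u(y)|\le Cs\mathcal M(y)$. So the map equal to $u$ on $D_4\setminus S$ and to $0$ on $\partial\Om$ is $CK_1$-Lipschitz, and we let $\hat u$ extend it.

In the iteration take $z_j=0$ for all $j$. Then \eqref{init} follows from \eqref{start} with $z=0$, and \eqref{P0} applied to $\min\{|u|,1\}$. Estimate \eqref{trec} follows from $v_j(0)=0$ and \eqref{P0} applied to $w$.

It remains to prove \eqref{xi} and \eqref{adj} for a suitable $\xi$, with $\Phi=0$ on $\partial\Om$. Null fields are now those orthogonal to the gradients of functions with zero trace on $\partial\Om\cap B_4$. This suffices for the end of the proof of Lemma \ref{Lkey}, since $\hat u-v$ is such a function.

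The distance from $V(\nabla v')$ to the set of matrices of rank at most one has zero trace on $\partial\Om$. By \eqref{P0} it is $O(E)$. Let $V(\xi)$ be a nearest matrix in this set to the mean of $V(\nabla v')$. Then \eqref{xi} holds, and $\xi=|\xi|\,b\otimes e$ for unit vectors $b\in\R^N$, $e\in\R^n$. Thus $\ba_0=I+(p-2)e\otimes e$. Put
\[
X=\frac{V(\nabla v')^Tb}{|V(\xi)|},\qquad Y=\frac{A(\nabla v)^Tb}{|A(\xi)|}.
\]
These are bounded vector fields equal to $e+O(E)$. Moreover $\nabla X=O(E)$, $X$ is normal to $\partial\Om$, and $Y$ is divergence free.

Let $\psi_0,\chi,\chi_1$ be as before, and put $\phi=\chi\lan X,\ba_0\nabla\psi_0\ran$. Since $\ba_0\nabla\psi_0$ is tangent, $\phi$ has zero trace. With the present meaning of null, \eqref{br} needs no boundary condition on $P$ or $W$. Taking $P=\chi\ba_0X$ and $W=\ba_0\nabla\psi_0$ gives
\[ \ba_0\nabla\phi\simeq\zeta\,\ba_0X\simeq(p-1)\zeta Y\simeq(p-1)\zeta e . \]
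Let $f$ have zero trace on $\partial\Om\cap B_4$, with $\ba_0\nabla f-(p-1)\zeta Y$ null. As before, $\|f-\phi\|_{W^{1,2}}\le CE$ and $\|f\|_{W^{1,\infty}(D_3)}\le C$. Since
\[ A'(\xi)(b\otimes\nabla\phi)=|\xi|^{p-2}\,b\otimes\ba_0\nabla\phi, \]
the map $\Phi=(p-1)^{-1}|\xi|\chi_1f\,b$ satisfies \eqref{adj}. This proves Theorem \ref{T2}. \hfill$\Box$

\medskip
To prove Corollary \ref{C1} we first show that
\begin{equation}\label{glob}
\fint_\Om|\nabla u|^{p-1}\le C\,d\,|\mu|(\overline\Om)/|\Om| .
\end{equation}
We may assume that $d=1$ and $|\mu|(\overline\Om)=\delta|\Om|$, with $\delta$ small and fixed. Taking $\chi=1$ in the proof of \eqref{cacc} gives $\fint_\Om\mathbf 1_{\{|u-z|<\la\}}|\nabla u|^p\le\delta\la$. This holds for all $z$ in the Neumann case, and for $z=0$ in the Dirichlet case. The argument for \eqref{init} gives such a $z$ with $|u-z|\le1$ on at least half of $\Om$. The argument for \eqref{tail} then bounds the contribution of $\{|u-z|>4\}$ to the left side of \eqref{glob}. H\"older's inequality bounds the rest, and \eqref{glob} follows.

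Now use \eqref{point} with $r=d$, together with \eqref{glob} and $|D(x,s)|\ge(s/d)^n|\Om|$. Fubini's theorem gives the first assertion of the corollary. The second follows from $\fint_{D(x,s)}|f|\le f^{**}((s/d)^n|\Om|)$ and a change of variables. \hfill$\Box$

\section{Appendix: Proof of Lemmas \ref{Lhom} and \ref{Lmean}}
We begin with Lemma \ref{Lhom} in the Neumann case. Let $B=B(y,\rho')$ and $G=\Om\cap B$. Choose smooth bounded convex domains $G_k\supset G$ with $|G_k\setminus G|\to0$. Let $v_k$ minimize
\[
\frac1p\int_{G_k}(k^{-2}+|\nabla f|^2)^{p/2}-\int_G\lan A(\nabla v),\nabla f\ran
\]
over $f\in W^{1,p}(G_k,\R^N)$, and put $h_k=(k^{-2}+|\nabla v_k|^2)^{1/2}$. Compare $v_k$ with a fixed Sobolev extension of $v$. The uniform convexity of $L^p$ then gives
\begin{equation}\label{conv}
\nabla v_k\to\nabla v\ \mbox{ in }L^p(G),\qquad\int_{(G_k\cap B)\setminus G}h_k^p\to0 .
\end{equation}
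The linear term vanishes on test functions supported in $B$. So $\nabla\cdot(h_k^{p-2}\nabla v_k)=0$ in $G_k\cap B$, with zero Neumann data on $\partial G_k\cap B$.

Solutions of this nondegenerate system are smooth up to a smooth portion of the boundary on which they have zero Neumann or Dirichlet data. See \cite[(2.7) and Section 3]{BL}, or combine the boundary $C^{1,\alpha}$ theorem of \cite{H} with Schauder theory. Let $\ba_k=I+(p-2)h_k^{-2}\nabla v_k^T\nabla v_k$. Differentiate the system in $y_i$, multiply by $\partial_iv_k$, and sum over $i$. The result is
\[
\nabla\cdot(\ba_k\nabla h_k^p)\ge p\min(1,p-1)\,h_k^{p-2}|\nabla^2v_k|^2 .
\]
Let $\nu$ be the outer normal and $\mathrm{II}\ge0$ the second fundamental form of $\partial G_k$. On $\partial G_k\cap B$ we have $\ba_k\nu=\nu$. Differentiating the boundary condition tangentially, as in \cite[Section 3.1.1]{G}, gives
\[
\lan\ba_k\nabla h_k^p,\nu\ran=-p\,h_k^{p-2}\sum_l\mathrm{II}(\nabla v_k^l,\nabla v_k^l)\le0 .
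\]
Hence, for $0\le\psi\in C_0^\infty(B)$,
\begin{equation}\label{subk}
\int_{G_k}\lan\ba_k\nabla h_k^p,\nabla\psi\ran\le-c\int_{G_k}\psi\,h_k^{p-2}|\nabla^2v_k|^2 .
\end{equation}

Put $V_k=h_k^{(p-2)/2}\nabla v_k$, and note that $|\nabla V_k|^2+|\nabla h_k^{p/2}|^2\le Ch_k^{p-2}|\nabla^2v_k|^2$. By (M1) in $G_k$, and by \eqref{subk} with $\psi$ the square of a cutoff, the analogue of \eqref{lip} holds for $h_k^p$ and $V_k$, uniformly in $k$. With \eqref{conv} this gives \eqref{lip}. It also gives weak convergence of $V_k$ and $h_k^{p/2}$ in $W^{1,2}(D(y,\rho))$ for every $\rho<\rho'$.

Along a subsequence, $h_k^{p/2}\ba_k\to|\nabla v|^{p/2}\ba(\nabla v)$ boundedly and a.e.\ in $D(y,\rho)$. The integral over $G_k\setminus G$ on the left of \eqref{subk} tends to zero by Schwarz's inequality. Writing $\nabla h_k^p=2h_k^{p/2}\nabla h_k^{p/2}$, we can therefore pass to the limit and obtain \eqref{sub} for smooth $\psi$. Density and Fatou's lemma give the general case. Finally, the identities $\int_{G_k}\nabla\cdot(\varphi V_k^l)=0$, $\varphi\in C_0^\infty(B)$, pass to the limit. They show that the rows of $V(\nabla v)$ are tangent to $\partial\Om$.

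In the Dirichlet case, extend $v$ by zero to $B$. Let $v_k$ minimize $\int_{G_k\cap B}(k^{-2}+|\nabla f|^2)^{p/2}$ over $f\in v+W_0^{1,p}(G_k\cap B)$. Any weak limit of $v_k-v$ vanishes a.e.\ off the convex set $G$, so it belongs to $W_0^{1,p}(G)$. The minimality of $v$ and uniform convexity again give \eqref{conv}. On $\partial G_k\cap B$ we have $\nabla v_k=b\otimes\nu$ with $b=\partial_\nu v_k$, and $\Delta v_k=\partial_{\nu\nu}v_k+(\operatorname{tr}\mathrm{II})b$. Taking the inner product of the system with $b$ gives
\[
\lan\ba_k\nabla h_k^p,\nu\ran=p\,h_k^{p-2}\big(1+(p-2)|b|^2h_k^{-2}\big)\lan b,\partial_{\nu\nu}v_k\ran=-p\,h_k^{p-2}|b|^2\operatorname{tr}\mathrm{II}\le0 .
\]
So \eqref{subk} holds, and we conclude as before. The rows of $V(\nabla v)$ are normal to $\partial\Om$, because the identities $\int_{G_k}\big(\partial_i(\varphi V^l_{k,j})-\partial_j(\varphi V^l_{k,i})\big)=0$ pass to the limit. This proves Lemma \ref{Lhom}. \hfill$\Box$

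\medskip
We turn to Lemma \ref{Lmean}. Fix a smooth function $0\le b\le1$ with $b=0$ on $B_{1/4}$ and $b=1$ off $B_{1/2}$. For a large constant $M$, let $\psi$ minimize
\[
\int_{D_4}\Big(\tfrac12\lan\ba\nabla\psi,\nabla\psi\ran+\tfrac23Mb|\psi|^{3/2}-\eta\psi\Big)
\]
over $W^{1,2}(D_4)$. The functional is coercive by \eqref{sob}. Replacing $\psi$ by $|\psi|$, we may assume that $\psi\ge0$. The Euler equation is \eqref{bal} with $\omega=Mb\sqrt\psi$, and $\varphi=1$ gives $\int\omega=1$. Off $B_{1/32}$ the function $\psi$ is a subsolution.

Let $y\in\Om$ with $3/4\le|y|\le3$, and put $s(\rho)=\sup_{D(y,\rho)}\psi$ for $\rho\le1/8$. By (M1) with $q=1/2$, $s(1/8)\le CM^{-2}$. Testing \eqref{bal} with $\psi$ times the square of a cutoff gives
\[ M\fint_{D(y,\rho/2)}\psi^{3/2}\le C\rho^{-2}s(\rho)^2 . \]
By (M1) with $q=3/2$, the quantity $T(\rho)=s(\rho)/(M^2\rho^4)$ therefore satisfies $T(\rho/4)\le CT(\rho)^{4/3}$. Since $T(1/8)\le CM^{-4}$, we can fix $M=M(n,p)$ so that $T(4^{-i}/8)$ stays bounded. Then $s(\rho)\to0$ as $\rho\to0$. Thus $\psi=0$ a.e.\ where $3/4\le|y|\le3$, and by minimality $\psi=0$ off $B_{3/4}$. We extend $\psi$ and $\omega$ by zero.

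Taking $\varphi=\min\{\psi,\la\}$ in \eqref{bal} gives $\int|\nabla\varphi|^2\le C\la$. By \eqref{sob}, $\vol\{\psi>\la\}\le C/\la$, and so $\int\sqrt\psi\le C$. Now (M1) gives $\psi\le C$ off $B_{1/8}$, and (M3) bounds the $C^{\alpha_0}$ norm of $\psi$ off $B_{1/5}$. Since $b=0$ on $B_{1/4}$, we get $\|\omega\|_{C^\alpha}\le\Lambda$ with $\alpha=\alpha_0/2$ and $\Lambda$ independent of $\eta$.

Finally, $\psi$ is a supersolution in $D_{1/4}$ and a solution in $D_{1/4}\setminus\overline B_{1/32}$. Take $\chi\in C_0^\infty(B_{1/12})$ equal to $1$ on $B_{1/16}$. Caccioppoli's inequality and (M1) near the support of $\nabla\chi$, followed by (M2), give
\[
1=\int\lan\ba\nabla\psi,\nabla\chi\ran\le C\Big(\int_{D_{1/8}}\psi^{q_0}\Big)^{1/q_0}\le C\inf_{D_{1/16}}\psi .
\]
This proves Lemma \ref{Lmean}. \hfill$\Box$

\medskip
\noindent\emph{Remark.} The interior theory also gives continuity of the gradient. That conclusion fails at the boundary of a convex domain, even if $n=p=2$, $N=1$ and $\mu=0$. Let $F$ be the Schwarz--Christoffel map of the upper half plane with
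\[ F'(z)=\prod_{k\ge1}(z-2^{-k})^{-4^{-k}} . \]
Its image is convex, and $u=\operatorname{Re}F^{-1}$ is harmonic with zero Neumann data. The function $|\nabla u|\circ F=1/|F'|$ tends to zero at each point $2^{-k}$, but it has a positive limit as $z\to0$ along the imaginary axis. So $\nabla u$ has no limit at $F(0)$.

\end{document}
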